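\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}

\title{Weil cohomologies in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider arbitrary Weil cohomologies, subject only to Kleiman's axioms, over an arbitrary algebraically closed field. We prove that their Betti numbers, the characteristic polynomials of correspondences in each degree, and the intersection numbers of motivated cycles are constant in smooth projective families. It follows that, over any algebraically closed field of positive characteristic, these characteristic polynomials have rational coefficients and are the same for all Weil cohomologies.

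The proof shows that every Weil cohomology specialises to one satisfying the Hodge--Riemann relations. For the latter, the validity of every regular sequent is constant in families. The equivalence of their categories of motives is therefore decided over the algebraic closure of the prime field.
\end{abstract}

\tableofcontents

\section*{Introduction}

Barbieri-Viale, Caramello and Lafforgue \cite{BCL} attach an abelian category of motives to any cohomology functor on a diagram of varieties. Their category is built from the regular theory of the functor, that is, from the list of inclusions which hold between the subspaces definable from the edges of the diagram. Two functors yield the same motives exactly when they have the same regular theory. The existence of motives thus becomes a question about how much of this theory is forced by geometry, whatever the cohomology.

We study this question for Weil cohomologies in the sense of Kleiman \cite{Kl94}, whose axioms include the weak and hard Lefschetz theorems. Over $\overline{\mathbb F}_p$, Katz and Messing \cite{KM} proved that the characteristic polynomial of a correspondence on each $H^i$ is rational and independent of the Weil cohomology. For $\ell$-adic cohomology this extends to larger fields by smooth and proper base change. No such tool is available for a general Weil cohomology, which is given one variety at a time and comes with neither sheaves nor a topology. Over larger fields, rationality and independence are among the expected consequences of the standard conjectures \cite{Kl68,Kl94}.

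Our main result (Theorem \ref{thm:main}) is that the axioms do control families. For every Weil cohomology, in every characteristic, the Betti numbers and all intersection numbers of motivated cycles are constant in a smooth projective family. In particular the theorem of Katz and Messing holds over every algebraically closed field of characteristic $p$ (Theorem \ref{thm:charp}). In characteristic $0$, the Betti numbers are the classical ones for every variety which degenerates semistably to strata built from curves and hypersurfaces, for instance to toric strata (Theorem \ref{thm:degeneration}). No conjecture is assumed.

The proof has three steps. We first write every motivated class as a quotient of two algebraic classes. The K\"unneth projectors are not known to be algebraic, and we replace them by the parts of highest degree of suitable Schur functors.

We then deduce positivity from the Lefschetz theorems. An algebraic class of negative rational Hodge norm would produce a ``volume polynomial'' with a non-real coefficient. On a high power of the variety this polynomial oscillates, and hard Lefschetz fails on an explicit projective bundle. Combined with the first step, this shows that $-1$ is not a sum of Hodge norms of motivated classes. Real algebra then provides a specialisation of the given cohomology which has the same Betti numbers and satisfies the Hodge--Riemann relations. We call such a cohomology polarised.

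Finally, we prove a theorem of the fixed part for polarised cohomologies. Applied to the denominators of the first step, it gives exact information about the original cohomology.

We do not settle the full problem of \cite{BCL}. The equality of the regular theories of the $\ell$-adic cohomologies over $\overline{\mathbb F}_p$ is not proved here, nor is the independence of the Betti numbers for all varieties in characteristic $0$. The constancy of \emph{all} regular sequents is proved only for polarised cohomologies.

Motivated cycles are due to Andr\'e, who proved deformation theorems for them in the classical cohomologies using monodromy \cite{An96,An06}. The construction of new Weil cohomologies from a numerical quotient goes back to Andr\'e and Kahn \cite{AK}, following Jannsen \cite{Ja}. The totality of Weil cohomologies is studied in \cite{BK}. Applying hard Lefschetz on projective bundles to obtain positivity is an idea of Bloch and Gieseker \cite{BG}; see also \cite{RT}. Lemma \ref{lem:fibre} is an axiomatic counterpart of arguments of de Cataldo and Migliorini \cite{dCM} and of the descent lemma of \cite{CKS}.

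Section \ref{sec:prelim} collects the background. Sections \ref{sec:fractions} to \ref{sec:flat} carry out the three steps, and section \ref{sec:main} proves the main theorem. Section \ref{sec:applications} contains the applications.

\section{Weil cohomologies and their regular theories}\label{sec:prelim}

\subsection{Conventions}

Let $k$ be an algebraically closed field and $k_0$ the algebraic closure of its prime field. A \emph{variety} is a connected smooth projective $k$-scheme. Cycles and ample classes have rational coefficients. Tate twists are trivialised.

A \emph{Weil cohomology} $H$ has coefficients in a field $F$ of characteristic $0$. It assigns to a variety of dimension $n$ a finite-dimensional graded algebra in degrees $0,\dots,2n$, with Poincar\'e duality, the K\"unneth formula and a cycle map. As in \cite{Kl94}, we also require:
\begin{itemize}
\item (weak Lefschetz) restriction to a smooth hyperplane section is bijective in degrees $<n-1$ and injective in degree $n-1$;
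\item (hard Lefschetz) $L^j:H^{n-j}\to H^{n+j}$ is bijective for every ample class $L$.
\end{itemize}

\begin{lemma}\label{lem:mixed}
Let $D$ and $\eta$ be ample classes on a variety $T$ and let $e\geq1$. Then multiplication by $D\eta^e$ is injective on $H^{\dim T-e-1}(T)$.
\end{lemma}

\begin{proof}
Take a smooth hyperplane section $T'$ whose class is a multiple of $D$. Up to a scalar, the map is the composite of the restriction to $T'$, of $\eta^e$, and of the Gysin map. In the degrees concerned, all three are bijective.
\end{proof}

A \emph{family} is a smooth projective morphism $X\to S$ with connected fibres, together with a relatively ample class $L$, where $S$ is a smooth connected quasi-projective $k$-scheme. A cycle $x$ on $X$ restricts to a cycle class $x_t$ on each fibre $X_t$, $t\in S(k)$. Any two points of $S(k)$ lie in the image of a smooth connected curve, so constancy can be checked over curves.

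\subsection{Regular sequents and ranks}\label{sec:ranks}

Let $D_k$ be the diagram whose vertices are the pairs $(X,i)$, with $X$ a variety, and whose edges are the algebraic correspondences of the appropriate degrees. A Weil cohomology is a representation of $D_k$ in $\Q$-vector spaces. It therefore has a regular theory and a category of motives in the sense of \cite{BCL}.

A regular formula defines a subspace of a finite direct sum $W$ of spaces $H^i(X)$. This subspace has the form $\{x\mid(\exists y)\ ux+vy=0\}$, where $u$ and $v$ are matrices of correspondences, and its dimension over $F$ is
\[
\dim W-\rk(u,v)+\rk(v).
\]
A sequent $\varphi\vdash\psi$ holds if and only if $\varphi$ and $\varphi\wedge\psi$ define subspaces of the same dimension. Its validity is thus determined by the ranks of finitely many matrices of correspondences.

\subsection{Motivated classes}

Let $L$ be an ample class on a variety $X$ of dimension $n$. By hard Lefschetz there is a unique operator $\Lambda$ of degree $-2$ such that $[L,\Lambda]$ acts on $H^c(X)$ as $c-n$. This gives an action of $\mathfrak{sl}_2$. For $x$ primitive of degree $i=n-m$, put
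\begin{equation}\label{eq:star}
*L^jx=(-1)^{i(i+1)/2}\,\frac{j!}{(m-j)!}\,L^{m-j}x .
\end{equation}
The \emph{Hodge form} is $q(x,y)=\int x\cdot *y$, and we write $q(x)=q(x,x)$. It is non-degenerate, and the decompositions by degree and by Lefschetz type are orthogonal for it.

A product of varieties is always given the sum of the ample classes of its factors. On $H^c(X)$ the operator $*$ is $(-1)^{c(c+1)/2}$ times the Weyl element $e^Le^{-\Lambda}e^L$. On a product these signs cancel the Koszul signs, so that (cf.\ \cite[\S1]{An96})
\begin{equation}\label{eq:mult}
q(x\otimes x',y\otimes y')=q(x,y)\,q(x',y'),\qquad q(u)=\Tr(u^\dagger u).
\end{equation}
Here $u$ is an even class on $X\times X'$, viewed as an operator, and $\dagger$ is the adjoint for $q$.

The \emph{motivated classes} form the smallest system of $\Q$-subspaces of the $H(X)$ which contains the algebraic classes and the classes of all the operators $\Lambda$, and which is stable under external products and algebraic correspondences. Motivated operators can be composed. They include $*$, the K\"unneth projectors $\pi_i$ and the Lefschetz projectors, all of which are polynomials in $L$ and $\Lambda$. Conversely, $\Lambda$ is a polynomial in $L$, the $\pi_i$ and the inverses of the hard Lefschetz isomorphisms \cite[\S1.4]{Kl68}. The motivated classes on a point form a subring $E\subseteq F$, the ring of \emph{motivated numbers}.

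\begin{definition}
A Weil cohomology is \emph{polarised} if the fraction field $Q$ of $E$ has an ordering such that $q(\alpha)>0$ for every $(X,L)$ and every non-zero motivated class $\alpha$ on $X$.
\end{definition}

Consider a finite direct sum $W=\bigoplus H(X_j)$. We give it the Poincar\'e pairing $\sum m_j\int_{X_j}$ and the corresponding Hodge form, for some positive rational weights $m_j$. A subspace of $W$ is \emph{motivated} if it is the image of a $Q$-linear combination of motivated operators.

\begin{lemma}\label{lem:nondeg}
Let $H$ be polarised. Motivated subspaces are stable under sums, intersections, orthogonals, and images and preimages by motivated operators. The form $q$ is non-degenerate on each of them. The Poincar\'e pairing is non-degenerate on each motivated $\mathfrak{sl}_2$-submodule.
\end{lemma}

\begin{proof}
The form $\Tr(u^\dagger u)$ is positive definite on the $Q$-algebra spanned by the motivated endomorphisms of $W$. Gram determinants show that $Q$-linearly independent elements of this algebra are $F$-linearly independent, so it is finite-dimensional. By positivity its radical is zero. Kernels and images of its elements are therefore images of idempotents, which gives the first assertion.

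If $\im u$ is the radical of $q$ on a motivated subspace, then $u^\dagger u=0$, whence $u=0$. Lastly, an $\mathfrak{sl}_2$-submodule is stable under $*$.
\end{proof}

\subsection{Extreme tensors}

Let $V=V_0\oplus\dots\oplus V_{2n}$ be a graded $\Q$-vector space with $\dim V_i=b_i$, and let $G=\prod GL(V_i)$. The symmetric group $\fS_N$ acts on $V^{\otimes N}$ with Koszul signs, commuting with the Lie superalgebra $\mathfrak{gl}(V)$. By \cite{BR},
\[
V^{\otimes N}=\bigoplus_{|\lambda|=N}S_\lambda V\otimes[\lambda],
\]
where $[\lambda]$ is the Specht module and the non-zero $S_\lambda V$ are irreducible under $\mathfrak{gl}(V)$. Moreover $S_\lambda V=0$ if and only if the diagram of $\lambda$ contains the box $(\dim V_{\rm even}+1,\dim V_{\rm odd}+1)$. In particular, the set of Schur functors which kill a super vector space determines its dimension.

Let $\fn^+$ and $\fn^-$ be the parts of $\mathfrak{gl}(V)$ which raise and lower the degree. A tensor is \emph{extreme} if it is killed by $\fn^+$. Tensor products of extreme tensors are extreme.

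Let $T_\lambda$ be the part of highest degree of a non-zero $S_\lambda V$. By irreducibility, $T_\lambda$ is the space of extreme vectors of $S_\lambda V$, and it generates $S_\lambda V$ under $\fn^-$. The branching rule for a direct sum computes it as follows. Remove from $\lambda$ its first $b_{2n}$ rows, then the first $b_{2n-1}$ columns of what is left, then the first $b_{2n-2}$ rows, and so on. If $\mu_i$ is the list of the lengths removed at step $i$, then $T_\lambda$ is the irreducible representation of $G$ of highest weight $(\mu_i)_i$. It determines $\lambda$.

\begin{lemma}\label{lem:extreme}
\begin{enumerate}[(i)]
\item Every $G$-endomorphism of the space of extreme tensors in $V^{\otimes N}$ is induced by an element of $\Q[\fS_N]$.
\item For each $m$ there is a partition $\kappa$ with $\dim T_\kappa=1$ and with the following property. If $\delta\subseteq V^{\otimes N}$ is a line of extreme tensors isomorphic to $T_\kappa^{\otimes2}$, then for each degree $d$ some element of $\Q[\fS_{m+N}]$ maps $(V^{\otimes m})_d\otimes\delta$ injectively to extreme tensors.
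\end{enumerate}
\end{lemma}

\begin{proof}
The space in (i) is $\bigoplus T_\lambda\otimes[\lambda]$, and the $T_\lambda$ are absolutely irreducible and pairwise non-isomorphic. This proves (i).

For (ii), take $\kappa$ with $T_\kappa=\bigotimes(\det V_i)^{c_i}$, where $m\ll c_0\ll c_1\ll\dots\ll c_{2n}$. The line $\delta$ generates a copy of $S_{\kappa'}V$, where $\kappa'$ corresponds to the exponents $2c_i$. By Pieri's rule, $M=V^{\otimes m}\otimes S_{\kappa'}V$ is the sum of the $S_\nu V$, taken over all ways of obtaining $\nu$ from $\kappa'$ by adding $m$ boxes in succession. Since the $c_i$ are far apart, adding a box without killing the Schur functor is the same as adding a box to one of the partitions $\mu_i$, subject to its having at most $b_i$ parts. Pieri's rule for $G$ therefore gives
\[
\dim M/\fn^-M=\sum\dim T_\nu=\dim V^{\otimes m}.
\]
On the other hand $V^{\otimes m}\otimes\delta$ generates $M$ under $\fn^-$. Hence $V^{\otimes m}\otimes\delta\to M/\fn^-M$ is bijective. The required element is the sum of the central idempotents of those $\nu$ for which $\deg T_\nu=d+\deg\delta$.
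\end{proof}

\section{Positivity and deformation}

Throughout this section $H$ is a Weil cohomology over $k$.

\subsection{Clearing denominators}\label{sec:fractions}

Fix $(X,L)$ of dimension $n$ and write $H(X)=V\otimes F$ by choosing a homogeneous basis. Representations of $G$ and maps between them will be defined over $\Q$, while vectors will have coefficients in $F$. An \emph{extreme embedding} of a representation is an injective $G$-map to the extreme tensors of some $V^{\otimes N}$. We shall use three observations.

\begin{enumerate}[(a)]
\item Extreme tensors are killed by the ample class of $X^N$, since $L\in\fn^+\otimes F$.
\item Let $f:\rho\to\rho'$ be a $G$-map. If a vector $x$ of $\rho$ is an algebraic class under one extreme embedding, then $f(x)$ is algebraic under every extreme embedding of $\rho'$. This follows from Lemma \ref{lem:extreme}(i).
\item A $G$-isomorphism between irreducible subrepresentations of $V^{\otimes N}$ multiplies $q$ by a positive rational number. Indeed, $\operatorname{End}_G(V^{\otimes N})$ is generated by permutations and K\"unneth projectors. By \eqref{eq:mult}, $\dagger$ agrees on this algebra with the adjoint for the Euclidean structure given by the basis. Now apply Schur's lemma.
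\end{enumerate}

\begin{definition}
A \emph{denominator} is a vector $s$ of a one-dimensional representation $\delta$ which, under some extreme embedding, is an algebraic class with $q(s)\in\Q_{>0}$. A vector of a representation $\rho$ is a \emph{fraction} if it is a sum of vectors $f(x)$, where $f:\rho'\to\rho$ is a $G$-map and, for some denominator $s\in\delta$, the vector $x\otimes s$ is algebraic under an extreme embedding of $\rho'\otimes\delta$.
\end{definition}

Denominators are stable under tensor products. Fractions are stable under sums, $G$-maps and tensor products. If $x$ is a non-zero fraction in an irreducible representation, then by (b) there is a single denominator $s$ such that $x\otimes s$ is algebraic under an extreme embedding.

By an \emph{expression} on $X$ we mean a class on a power of $X$ built from $\Lambda$ and from cycles on powers of $X$, using sums, external products and algebraic correspondences between powers of $X$.

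\begin{lemma}\label{lem:fractions}
Every expression is a fraction. In particular, if its value is a number $e$, there are cycles $z$ and $s$ on a power of $X$ with
\[
z=e\,s,\qquad s\neq0\qquad\text{in cohomology.}
\]
These cycles are obtained from $L$, the diagonal and the cycles of the expression by products, permutations and rational linear combinations, following a recipe which depends only on the expression and on the Betti numbers of $X$.
\end{lemma}

\begin{proof}
We first construct denominators. Let $T_\kappa$ be one-dimensional and put $N=|\kappa|$. Choose a primitive idempotent $\varepsilon\in\Q[\fS_N]$ of type $\kappa$ fixed by $\sigma\mapsto\sigma^{-1}$. Its image in $H(X^N)$ is an $\mathfrak{sl}_2$-submodule, so $\deg T_\kappa=nN+j$ with $j\geq0$. The correspondence $s=L^j\varepsilon$ is an algebraic class of degree $2(nN+j)$ in $\im\varepsilon\otimes\im\varepsilon$. Hence it lies in the line $T_\kappa\otimes T_\kappa$. As an operator it maps the lowest line of $\im\varepsilon$ isomorphically to the highest one, and \eqref{eq:star}, \eqref{eq:mult} give $q(s)=(j!)^2$. So $s$ is a denominator.

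By Lemma \ref{lem:extreme}(ii), every algebraic class on a power of $X$ is now a fraction. So are its K\"unneth components, as the projections onto them are $G$-maps.

Let $u\in H^i(X)\otimes H^{i'}(X)$ be the class of a K\"unneth projector or of a hard Lefschetz isomorphism. It is a fraction, and it is a non-degenerate tensor of some rank $b$. The vector $\det u\in\det H^i\otimes\det H^{i'}$ is a fraction. Its norm is a positive rational multiple of $\det(u^\dagger u)$, and $u^\dagger u$ acts on each Lefschetz component by a positive rational number. Hence $\det u\otimes s$ is a denominator for a suitable denominator $s$. By Cramer's rule, $u^{-1}\otimes\det u$ is the image of $u^{\otimes(b-1)}$ under a $G$-map. Thus the inverse tensor $u^{-1}$ is a fraction.

It follows that the Poincar\'e pairing and the inverses of the hard Lefschetz isomorphisms are fractions. Applying a correspondence amounts to taking a tensor product with its class and with copies of the Poincar\'e pairing, and then applying a $G$-map. This proves the first assertion.

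The second assertion is the case of the trivial representation. For the last one, observe that all the choices made concern only $V$ and the representations of $G$.
\end{proof}

Finitely many motivated classes involve only finitely many pairs $(X_j,L_j)$. Let $X$ be their product. Pullback embeds $H(X_j)$ in $H(X)$, commutes with $\Lambda$, multiplies $q$ by a positive rational number and has an algebraic left inverse. So the given classes all become expressions on $X$. The same reduction applies to several families over a common base.

\begin{corollary}\label{cor:norms}
Any finite sum of numbers $q(\alpha)$, with $\alpha$ motivated, is a positive rational multiple of $q(z)$, where $z$ is the class of a cycle of pure dimension $a\geq1$ on some $(X,L)$ and $Lz=0$.
\end{corollary}

\begin{proof}
We may assume that each $\alpha$ is an expression lying in some $H^i(X)$, which is an irreducible representation. By Lemma \ref{lem:fractions} and observations (a) and (c), $q(\alpha)$ is a positive rational multiple of $q(z)$ for a homogeneous algebraic class $z$ killed by $L$.

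Put $\nu(z)=q(z)/q(\pt)$, noting that $q(\pt)\in\Q_{>0}$. Then $\nu(z\otimes z')=\nu(z)\nu(z')$. If $z$ and $z'$ have the same positive dimension, then
\[
\nu(z\otimes\pt+\pt\otimes z')=\nu(z)+\nu(z').
\]
The difference of the two rulings of $\PP^1\times\PP^1$ is killed by their sum and has $\nu=2$. So every positive rational number is the value of $\nu$ on a one-cycle killed by $L$. Tensoring with such one-cycles, we can absorb the coefficients and equalise the dimensions of the terms. We then add them by the displayed formula.
\end{proof}

\subsection{An inequality forced by the Lefschetz theorems}

\begin{lemma}\label{lem:inequality}
Let $z$ be the class of a cycle of pure dimension $a\geq1$ on $(X,L)$, with $Lz=0$. Then $q(z)$ is not a negative rational number.
\end{lemma}

\begin{proof}
Suppose that it is. We may enlarge $F$.

\emph{Step 1: an imaginary eigenvalue.} Put $n=\dim X$ and $m=n-2a$. Then $z=L^mz_0$ with $z_0$ primitive of degree $2a$, and $q(z)=(-1)^am!\,c$, where $c=\int z_0z$. On $X'=(\PP^1)^n$, with its standard classes $h_j$, put
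\[
L'=\sum h_j,\qquad z_0'=\prod_{j=1}^a(h_{2j-1}-h_{2j}),\qquad z'=L'^mz_0'.
\]
The class $z'_0$ is primitive and $c'=\int z_0'z'=(-2)^am!$. Hence $cc'\in\Q_{<0}$.

On $Z=X\times X'$ put $L_Z=L+L'$ and $M=2n-2a$. The class $w=z\otimes z'$ is algebraic of codimension $M$, and $L_Zw=0$. The classes $e_1=z_0\otimes1$ and $e_2=1\otimes z_0'$ are primitive, and
\[
L_Z^Me_1=d_1\,z\otimes\pt,\qquad L_Z^Me_2=d_2\,\pt\otimes z',
\]
\[
we_1=c\,\pt\otimes z',\qquad we_2=c'\,z\otimes\pt,
\]
with $d_1,d_2\in\Q_{>0}$. So there is a non-zero primitive class $v\in H^{2a}(Z)$ such that
\[
wv=\mu L_Z^Mv,\qquad \mu^2=cc'/d_1d_2\in\Q_{<0}.
\]
We fix an embedding of $K=\Q(\mu)$ in $\mathbb C$.

\emph{Step 2: a non-real volume polynomial.} Some non-zero multiple $\gamma w$ equals $\ch\mathcal F_1-\ch\mathcal F_2$ for vector bundles $\mathcal F_1,\mathcal F_2$ on $Z$. Write $\mathcal F_2$ as a quotient of $r$ copies of a line bundle whose class is a negative multiple of $L_Z$, and add the kernel to $\mathcal F_1$. After a twist, we obtain an ample bundle $\mathcal E$ of rank $r$ with
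\[
\ch\mathcal E=r\exp(\beta L_Z)+\gamma w,\qquad\beta\in\Q .
\]
Let $Y=\PP(\mathcal E)$, let $\xi$ be its tautological ample class, and put $d=r-1+M=\dim Y-2a$.

The $K$-span of the classes $\xi^iL_Z^jv$, for $i<r$ and $j\leq M$, is stable under $\xi$ and $L_Z$. Its part of highest degree is spanned by $v'=\xi^{r-1}L_Z^Mv$. Thus homogeneous polynomials in $\xi,L_Z$ of degree $>d$ kill $v$, and for a rational polynomial $P$ of degree $d$ we have $Pv=\vol(P)\,v'$ with $\vol(P)\in K$.

The direct image of $\xi^{r-1+j}$ is the $j$-th complete symmetric function of the Chern roots of $\mathcal E$. For $j<M$ it is a rational multiple of $L_Z^j$. For $j=M$ it is such a multiple plus $(M-1)!\,\gamma w$. Consequently $g(t)=\vol((\xi+tL_Z)^d)$ is a polynomial of degree $M$ whose constant term is not real and whose other coefficients are rational.

Choose a rational $t_0\geq0$ with $g'(t_0)\neq0$, and put $A=\xi+t_0L_Z$. Then $g'(t_0)/g(t_0)$ is a non-real element of $K$; let $\alpha\in\Q$ be its real part. For a suitable rational multiple $B$ of $L_Z-(\alpha/d)A$, we get
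\[
\varphi(t):=\frac{\vol((A+tB)^d)}{\vol(A^d)}=1+\mathrm i\omega t+O(t^2),\qquad \pi<\omega<4 .
\]

\emph{Step 3: oscillation.} Let $N$ be a large integer and $\tau\in(0,1)$ a rational number. On $W=Y^N\times\PP^1\times\PP^1$, write $h_+,h_-$ for the point classes of the last two factors, and $A_j,B_j$ for the classes $A,B$ on the $j$-th copy of $Y$. The classes
\[
C_t=\sum_{j=1}^N\Big(A_j+\frac tNB_j\Big)+(1-\tau t)h_++(1+\tau t)h_-
\]
are ample for $t=\pm1$. Let $T\to W$ be the projective bundle of a sum of two line bundles whose classes are the same positive multiple of $C_1$ and of $C_{-1}$. It carries an ample class $\eta$ with $(\eta-C_1)(\eta-C_{-1})=0$. Hence
\begin{equation}\label{eq:segre}
\eta^{j+1}=\eta\cdot\frac{j+1}2\int_{-1}^1C_t^j\,dt+R_{j+1},
\end{equation}
where $R_{j+1}$ is a homogeneous polynomial of degree $j+1$ in $C_1,C_{-1}$.

Put $e=Nd+2$. The class $u=v^{\otimes N}$ is non-zero on $T$, and its degree is $2aN=\dim T-e-1$. It is killed by every monomial of degree $>e$ in the $A_j,B_j,h_\pm$. So \eqref{eq:segre} gives
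\[
h_\pm\eta^eu=p_\pm I_\pm u',\qquad \eta^{e+1}u=p_0I_0u',
\]
where $u'=\vol(A^d)^N\,\eta\,h_+h_-\,v'^{\otimes N}$, the $p_\pm,p_0$ are positive rationals, and
\[
I_\pm=\int_{-1}^1\varphi(t/N)^N(1\pm\tau t)\,dt,\qquad
I_0=\int_{-1}^1\varphi(t/N)^N(1-\tau^2t^2)\,dt .
\]
These three integrals belong to $K$.

As $N\to\infty$, $\varphi(t/N)^N$ tends to $e^{\mathrm i\omega t}$ uniformly on $[-1,1]$. Put $\sigma=\sin\omega-\omega\cos\omega$. When $N\to\infty$ and $\tau\to1$,
\[
I_\pm\longrightarrow\frac{2\sin\omega}\omega\pm\frac{2\mathrm i\sigma}{\omega^2},\qquad I_0\longrightarrow\frac{4\sigma}{\omega^3}.
\]
For $\pi<\omega<4$ we have $\sin\omega<0<\sigma$. So $0$ is interior to the triangle formed by the three limits, and we may fix $N$ and $\tau$ so that it is interior to the triangle $I_+,I_-,I_0$. There are then positive numbers $a_\pm,a_0$ with
\[
a_+p_+I_++a_-p_-I_-+a_0p_0I_0=0.
\]
This relation is unique up to scaling and $K$ is a rational plane, so the $a_\pm,a_0$ may be taken rational. The class $D=a_+h_++a_-h_-+a_0\eta$ is ample, and $D\eta^eu=0$. This contradicts Lemma \ref{lem:mixed}.
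\end{proof}

\subsection{Polarised specialisations}

\begin{theorem}\label{thm:polarised}
For every Weil cohomology $H$ there is a polarised Weil cohomology $\bar H$ over $k$ with the same Betti numbers, such that the rank of any matrix of correspondences on $\bar H$ is at most its rank on $H$.
\end{theorem}

\begin{proof}
Let $P\subseteq E$ be the set of finite sums of numbers $q(\alpha)$, for all $(X,L)$ and all motivated $\alpha$. It is stable under sums and, by \eqref{eq:mult}, under products. It contains the squares, as one sees by taking $X$ to be a point. By Corollary \ref{cor:norms} and Lemma \ref{lem:inequality}, it does not contain $-1$. Therefore there is a ring homomorphism $\chi:E\to Q$ to an ordered field with $\chi(P)\geq0$ \cite[\S4.3]{BCR}. We take $Q$ to be the fraction field of $\chi(E)$.

Consider the category whose objects are finite direct sums of spaces $H^i(X)$ and of their K\"unneth summands, and whose arrows are the motivated operators. It is a rigid $E$-linear tensor category. We use the ordinary symmetry of vector spaces, which is motivated because the $\pi_i$ are. Extend scalars by $\chi$, divide the Hom spaces by the kernels of the trace pairings, and call $\mathcal M$ the pseudo-abelian envelope of the result.

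Gram determinants of size greater than $\dim_F\operatorname{Hom}_F(W,W')$ vanish in $E$. So the Hom spaces of $\mathcal M$ are finite-dimensional over $Q$. Before taking the quotient, the form $\chi\Tr(u^\dagger u)$ is positive semi-definite by \eqref{eq:mult}, and its kernel is that of the trace pairing. It is thus positive definite on the quotient. The endomorphism algebras are therefore semisimple, and $\mathcal M$ is semisimple abelian \cite[Lemma 2]{Ja}.

The unit object has endomorphism ring $Q$, and every object is killed by an exterior power. By \cite[Th\'eor\`eme 7.1]{De}, $\mathcal M$ has a fibre functor $\omega$ over some extension of $Q$. Put $\bar H^i(X)=\omega(H^i(X))$.

The structure maps of $H$ are motivated. So are the inverses of the K\"unneth, duality and hard Lefschetz isomorphisms, as well as left inverses to the restriction maps in weak Lefschetz. Dimensions are preserved, since they are traces of identities. Hence $\bar H$ is a Weil cohomology with the same Betti numbers as $H$. Its motivated classes are the images of those of $H$, so it is polarised. Finally, an exterior power of an operator which vanishes for $H$ vanishes for $\bar H$.
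\end{proof}

\subsection{The fixed part}\label{sec:flat}

Let $C$ be a smooth projective curve, and let $\cY\to C$ be a surjective morphism from a variety of dimension $n+1$. All fibres have the same class $\phi\in H^2(\cY)$. Suppose that one fibre is $\sum m_jY_j$ with all $Y_j$ smooth. Let
\[
r:V=H(\cY)\longrightarrow V'=\bigoplus_j H(Y_j)
\]
be the restriction, and let $J\subseteq V$ be the sum of the images of the Gysin maps of the $Y_j$.

\begin{lemma}\label{lem:fibre}
If $H$ is polarised, the kernel of multiplication by $\phi$ is $J+\ker r$.
\end{lemma}

\begin{proof}
Fix an ample class $L$ on $\cY$, and give $V'$ the pairing $\sum m_j\int_{Y_j}$. We have
\[
\langle ry,ry'\rangle=\int\phi yy',\qquad \ker r=J^\perp,\qquad \phi J=0 .
\]
This gives one inclusion.

A finite-dimensional graded $F[L]$-module is a direct sum of strings $x,Lx,\dots,L^jx$ with $L^{j+1}x=0$. Call the integer $\deg x+j$ the \emph{centre} of such a string. If a module satisfies hard Lefschetz about the degree $c$, the strings of any submodule have centre $\geq c$, with equality exactly when $x$ is primitive. By duality, the strings of any quotient have centre $\leq c$.

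Let $S\subseteq J$ be the submodule generated by the primitive classes of $V$ which lie in $J$. It is a motivated $\mathfrak{sl}_2$-submodule. By Lemma \ref{lem:nondeg}, $V=S\oplus S^\perp$, and so $J=S\oplus J'$ with $J'=J\cap S^\perp$.

The submodule $J'$ of $V$ contains no non-zero primitive class, so its strings have centre $\geq n+2$. It is also a quotient of $V'$ with degrees raised by $2$, so they have centre $\leq n+2$. Now $r(S^\perp)\cong S^\perp/J^\perp$ is dual to $J'$. All its strings therefore have centre
\[
2(n+1)-(n+2)=n .
\]
Thus $r(S^\perp)$ is generated by primitive classes of $V'$. It is a motivated $\mathfrak{sl}_2$-submodule, and the pairing is non-degenerate on it.

Suppose that $\phi y=0$ and write $y=y_1+y_2$ with $y_1\in S$ and $y_2\in S^\perp$. Then $\phi y_2=0$, so $ry_2$ is orthogonal to $r(S^\perp)$. Hence $ry_2=0$.
\end{proof}

Let now $X\to U$ be a family over a non-empty open subset $U$ of $C$.

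\begin{lemma}\label{lem:fixed}
Let $x$ be a cycle on $X$. Assume either that $H$ is polarised and $x_s\neq0$ in $H(X_s)$ for some $s\in U(k)$, or that $H$ is arbitrary and $x_s\neq0$ in $\bar H(X_s)$ for some $s$. Then there are classes $\sigma_t\in H(X_t)$, for $t\in U(k)$, such that:
\begin{enumerate}[(i)]
\item $\int z_t\sigma_t$ is independent of $t$ for every cycle $z$ on $X$;
\item $\int x_t\sigma_t\neq0$.
\end{enumerate}
In particular $x_t\neq0$ in $H(X_t)$ for every $t$.
\end{lemma}

\begin{proof}
Apply \cite[Theorem 4.1]{dJ} to a projective compactification of $X$ over $C$. We obtain a variety $\cY\to C$ and a proper, surjective, generically finite morphism $\pi:\cY_U\to X$, such that the fibre $\sum m_jY_j$ over $s$ has smooth components. Write $\pi_j:Y_j\to X_s$ for the induced maps and $i_s:X_s\to X$ for the inclusion.

The graph of $\pi$ is a cycle on $\cY\times X$. Its restriction to $\cY\times X_t$ defines a map $\mu_t:H(\cY)\to H(X_t)$. For a cycle $z$ on $X$, let $\tilde z$ be a cycle on $\cY$ extending $\pi^*z$. The projection formula for cycles gives
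\begin{equation}\label{eq:proj}
\mu_t(\tilde z)=\deg(\pi)\,z_t,\qquad\int_{X_t}z_t\,\mu_t(y)=\int_{\cY}\phi\,\tilde z\,y\quad(y\in H(\cY)).
\end{equation}

We have $\mu_s(y)=\sum m_j\pi_{j*}(y|_{Y_j})$, so $\mu_s$ kills $\ker r$. The composite of $\mu_s$ with the Gysin map of $Y_j$ is the correspondence $i_s^*i_{s*}\pi_{j*}$. It is zero because $X_s$ has trivial normal bundle. So $\mu_s$ also kills $J$.

If $H$ is polarised, Lemma \ref{lem:fibre} and the first equality in \eqref{eq:proj} show that $\phi\tilde x\neq0$. In the other case, the same argument shows that the cycle $\phi\tilde x$ is non-zero in $\bar H(\cY)$. It is then non-zero in $H(\cY)$ by Theorem \ref{thm:polarised}.

In both cases choose $y\in H(\cY)$ with $\int\phi\tilde xy\neq0$, and put $\sigma_t=\mu_t(y)$. The second equality in \eqref{eq:proj} gives (i) and (ii).
\end{proof}

\subsection{The main theorem}\label{sec:main}

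An \emph{expression on a family} $X\to S$ is formed as in section \ref{sec:fractions}, from the symbol $\Lambda$ and from cycles on the fibre powers of $X$ over $S$. It can be evaluated on each fibre. Likewise, a regular sequent written with families over $S$ and correspondences between them over $S$ gives a sequent over $D_k$ for each $t\in S(k)$.

\begin{theorem}\label{thm:main}
Let $H$ be a Weil cohomology over an algebraically closed field $k$, and let $X\to S$ be a family. The following are independent of $t\in S(k)$:
\begin{enumerate}[(i)]
\item the Betti numbers $\dim H^i(X_t)$;
\item the value $e(t)\in F$ of any numerical expression on the family, and in particular the characteristic polynomial on each $H^i(X_t)$ of any correspondence of degree $0$ on $X$ over $S$;
\item if $H$ is polarised, the validity at $t$ of any regular sequent written with families and correspondences over $S$.
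\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $S=U$ is a curve.

(i) By Theorem \ref{thm:polarised} we may assume that $H$ is polarised. Let $j\geq0$, and let $\varepsilon$ be a primitive idempotent of type $\lambda$ in $\Q[\fS_N]$. The correspondence $\varepsilon\circ(L^j)^{\otimes N}$ is a cycle on a fibre power of $X$. Its class vanishes at $t$ if and only if $S_\lambda$ kills the image of $L^j$ in $H(X_t)$. By Lemma \ref{lem:fixed}, this condition does not depend on $t$. Letting $\lambda$ vary, we find that the rank of $L^j$ is constant. So the Jordan type of $L$ is constant, and by hard Lefschetz it determines the Betti numbers.

(ii) By (i), the recipe of Lemma \ref{lem:fractions} is the same for all fibres, and it is the same for $H$ and for $\bar H$. Carrying it out over $U$ gives cycles $z$ and $s$ on a fibre power of $X$ such that $z_t=e(t)s_t$ in $H$ for all $t$, and such that $s_t\neq0$ in $\bar H$. Apply Lemma \ref{lem:fixed} to $s$. Then
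\[
e(t)=\frac{\int z_t\sigma_t}{\int s_t\sigma_t}
\]
is constant. For a correspondence $\gamma$, the traces $\Tr(\pi_i\gamma^j)$ are numerical expressions, and they determine the characteristic polynomial on $H^i$.

(iii) By section \ref{sec:ranks}, it suffices to show that a matrix $u$ of correspondences over $S$ has constant rank on the relevant sum of cohomology groups. By Lemma \ref{lem:nondeg}, $q$ is non-degenerate on the kernel and on the image of $u_t$. So $u_t^\dagger u_t$ has the same kernel as $u_t$ and is invertible on the orthogonal of that kernel. The rank of $u_t$ is thus the number of non-zero eigenvalues of $u_t^\dagger u_t$, counted with multiplicity. The traces of the powers of this operator are numerical expressions on the fibre product of the families involved. They are constant by (ii).
\end{proof}

\begin{remarks}
\begin{enumerate}[(a)]
\item Parts (i) and (ii) are statements about $H$ itself. The homomorphism $\chi$ may have a kernel, but in (ii) the cohomology $\bar H$ serves only to show that one algebraic class is non-zero.
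\item For general $H$, the proof of (iii) gives the constancy of the number of non-zero eigenvalues of $u_t^\dagger u_t$. This number is a lower bound for $\rk u_t$, and we do not prove that the two are equal.
\end{enumerate}
\end{remarks}

\section{Application to motives}\label{sec:applications}

Any finite collection of varieties, ample classes and cycles over $k$ spreads out over a smooth connected affine $k_0$-scheme $S_0$. The $k$-scheme $S=S_0\times_{k_0}k$ is connected. It has a point at which we recover the given collection, and points of $S_0(k_0)$, at which the collection is defined over $k_0$. Theorem \ref{thm:main} compares the two.

\subsection{Independence of the cohomology in positive characteristic}

\begin{theorem}\label{thm:charp}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a variety over $k$, and let $\gamma$ be a correspondence of degree $0$ on $X$. For each $i$, the polynomial
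\[
\det\big(T-\gamma\mid H^i(X)\big)
\]
has rational coefficients and is the same for all Weil cohomologies $H$ over $k$. In particular, every Weil cohomology has the $\ell$-adic Betti numbers.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}(ii), we may replace $(X,\gamma)$ by a pair which is defined over a finite field and does not depend on $H$. Composing $H$ with base change gives a Weil cohomology over $k_0=\overline{\mathbb F}_p$. By \cite[Theorem 1]{KM}, the characteristic polynomial $P_i$ of Frobenius on $H^i(X)$ is the $\ell$-adic one.

The $P_i$ are rational and pairwise coprime. So $\pi_i$ is a rational polynomial in Frobenius, which can be chosen independently of $H$. By the Lefschetz trace formula, $\Tr(\pi_i\gamma^j)$ is $(-1)^i$ times an intersection number of algebraic cycles which do not depend on $H$.
\end{proof}

\subsection{A criterion over the prime field}

\begin{corollary}
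Every Weil cohomology over $k$ has the same ring of motivated numbers as its restriction to $k_0$. If $H$ and $H'$ are polarised, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item the categories of motives attached in \cite{BCL} to $H$ and $H'$ are equivalent, compatibly with the representations of $D_k$;
\item $H$ and $H'$ have the same regular theory on $D_k$;
\item $H$ and $H'$ have the same regular theory on $D_{k_0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{thm:main}(ii) by spreading out. The equivalence of (i) and (ii) is the criterion of \cite[\S2.4]{BCL}, and (ii) clearly implies (iii).

Conversely, spread out a sequent over $D_k$ and specialise it to a point of $S_0(k_0)$. By Theorem \ref{thm:main}(iii), this changes its validity neither for $H$ nor for $H'$.
\end{proof}

\subsection{Degenerations in characteristic zero}

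Assume now that $k$ has characteristic $0$. Let $\cT$ be the category of direct summands of sums of Tate twists of Chow motives of products of curves and smooth hypersurfaces in projective spaces. It contains the motives of abelian varieties, smooth projective toric varieties and flag varieties.

\begin{lemma}\label{lem:T}
On $\cT$, every polarised Weil cohomology factors through numerical equivalence. The dimensions of the cohomology of the objects of the resulting semisimple category of numerical motives do not depend on the polarised cohomology.
\end{lemma}

\begin{proof}
For a curve or a hypersurface, the cohomology outside the middle degree is spanned by powers of $L$. So the $\pi_i$ and $\Lambda$ are given by cycles which do not depend on $H$. The same then holds for products. If a cycle $\alpha$ on such a product is numerically trivial, then $q(\alpha)=0$, because $*\alpha$ is algebraic. Hence $\alpha$ vanishes in every polarised cohomology.

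Numerical motives form a semisimple category by \cite{Ja}. The dimension of the image of an idempotent $e$ in degree $i$ is $\Tr(\pi_ie)$, which is an intersection number up to the sign $(-1)^i$.
\end{proof}

We use two known constructions on the category $DM$ of geometric motives with rational coefficients. We write $h(X)$ for the cohomological motive of $X$, and omit twists and the corresponding even shifts.

The first is the weight complex, an exact tensor functor from $DM(k)$ to bounded complexes of Chow motives up to homotopy \cite{Bo,Ao}. Applying $H$ termwise and taking cohomology extends $H$ to a tensor functor from $DM(k)$ to super vector spaces. The weight complex of a projective strict normal crossings divisor is the \v Cech complex of its strata.

The second is Ayoub's nearby motive at a point $c$ of a smooth curve $C$ with generic point $\eta$ \cite[Chapitre 3]{Ay}. It is an exact tensor functor $\psi:DM(k(C))\to DM(k)$ which is the identity on motives coming from $k$. For $\cY\to C$ projective, the map $h(\cY)\to\psi h(\cY_\eta)$ factors through $h(\cY_c)$. If $\cY$ is smooth and $\cY_c$ is a reduced strict normal crossings divisor, then $\psi h(\cY_\eta)$ belongs to the thick subcategory generated by the twists of the motives of the closed strata of $\cY_c$.

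\begin{theorem}\label{thm:degeneration}
Let $\cY\to C$ be a surjective morphism with connected fibres from a variety to a curve. Suppose that one fibre $\cY_c$ is a reduced strict normal crossings divisor whose closed strata have their motives in $\cT$. Then every smooth fibre has the same Betti numbers in all Weil cohomologies. The same holds for every variety obtained from such fibres by taking products, smooth hyperplane sections and deformations.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:polarised}, it suffices to consider polarised $H$. Let $X\to U$ be the family of smooth fibres over points other than $c$.

We claim that a cycle $x$ on a fibre power $X'$ of $X$ vanishes in the cohomology of the fibres if and only if $H\psi(x)=0$. Choose a smooth projective compactification $\cY'\to C$ of $X'$ whose fibre over $c$ has strict normal crossings support, and extend $x$ to $\tilde x$. By the proof of Lemma \ref{lem:fixed}, with $\pi$ the identity, $x$ vanishes on the fibres if and only if $\phi\tilde x=0$.

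Suppose that $\phi\tilde x=0$. By Lemma \ref{lem:fibre}, applied to the fibre over $c$, we have $\tilde x\in J+\ker r$. The map $H(\cY')\to H\psi h(X'_\eta)$ kills $J$, because the Gysin maps of the components become zero on the generic fibre. It kills $\ker r$, because it factors through the cohomology of the \v Cech complex of $\cY'_c$. Hence $H\psi(x)=0$.

Conversely, suppose that $H\psi(x)=0$. Over $k(C)$, consider the composite
\[
h(\cY')\xrightarrow{\ \tilde x\ }h(\cY')\longrightarrow h(C)\longrightarrow h(\eta)
\]
of multiplication, direct image and restriction to the generic point. It factors through multiplication by $x$ on $h(X'_\eta)$, so $H\psi$ kills it. Under $H\psi$ the last arrow becomes a unital graded map $H(C)\to F$, which must be the projection onto $H^0(C)$. The composite therefore becomes $y\mapsto\int\phi\tilde xy$. Hence $\phi\tilde x=0$, and the claim follows.

Apply the claim to the correspondences $\varepsilon\circ(L^j)^{\otimes N}$, as in the proof of Theorem \ref{thm:main}(i). We find that $L^j$ has the same rank on $H(X_t)$ as on $H\psi h(X_\eta)$. The weight complex of $\psi h(X_\eta)$ can be taken to have its terms in $\cT$. By Lemma \ref{lem:T}, the latter rank is computed in numerical motives and does not depend on $H$. So the Jordan type of $L$ on $H(X_t)$, and with it the Betti numbers, do not depend on $H$.

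Independence of the Betti numbers passes to products by the K\"unneth formula, and to deformations by Theorem \ref{thm:main}(i). For a smooth hyperplane section, weak Lefschetz and duality determine all the Betti numbers except the middle one. That one is determined by the Euler characteristic, which is the self-intersection number of the diagonal.
\end{proof}

\end{document}
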